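\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{Thm}{Theorem}
\newtheorem*{Prop}{Proposition}
\newcommand{\A}{\mathbf A}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\kk}{\mathbf k}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Darmon's cycles in arbitrary weight]{Darmon's cycles in arbitrary even weight and a Gross--Zagier formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend G\"artner's construction of Darmon's points to Hilbert modular forms of any even weight. For a quadratic ring class character and a form which occurs on a Shimura curve, we prove that the resulting classes are Abel--Jacobi images of Heegner cycles. For elliptic curves, we show that the corresponding Darmon points satisfy the Gross--Zagier formula of Yuan, Zhang and Zhang, with the same constant.
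\end{abstract}

\maketitle

\section{Introduction}

Heegner points are algebraic, and their heights are derivatives of $L$-functions. Both facts rest on the auxiliary quadratic extension $K/F$ being CM. For an extension with a single complex place, Darmon \cite[Chapter 8]{Da} and Darmon--Logan \cite{DL} replaced CM points by real tori on a Hilbert modular variety. G\"artner \cite{G} extended this construction to quaternionic Shimura varieties.

G\"artner's definition uses Yoshida's period conjecture. He conjectures that the points are algebraic \cite[Conjecture 5.1.1]{G}, and that their heights are multiples of $L'$ by an unspecified factor \cite[\S5.4]{G}. Assuming algebraicity, he proves that a non-torsion point forces the quaternion algebra to be the one predicted by local root numbers \cite[Proposition 5.3.1]{G}.

The construction has since been extended to arbitrary base fields \cite{GMS,GMM}, and a height formula is also conjectured in \cite{GMM}. Guitart and Molina \cite{GM} study the required period relation for curves of non-square conductor parametrized by a Shimura curve. They prove it for $M_2(F)$, and up to the square root of a rational number for other algebras. The closest algebraicity theorems concern the $p$-adic construction and genus characters: see Bertolini--Darmon \cite{BD}, and Seveso \cite{Se} for the higher weight cycles of \cite{RS}. Their proofs use $p$-adic families, which have no archimedean counterpart.

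We now describe our results. Let $F$ be totally real of degree $d\geq2$, with real places $\tau_1,\dots,\tau_d$. Let $B/F$ be a quaternion algebra whose split real places are $\tau_1,\dots,\tau_r$; we allow $B=M_2(F)$. Let $K\subset B$ be a quadratic extension in which the split real places are $\tau_2,\dots,\tau_r$. Let $\pi$ be a cuspidal representation of $\mathrm{PGL}_2(\A_F)$ generated by a Hilbert modular form of even weights, not necessarily parallel.

To a ring class character $\chi$ of $K$ we attach an $(r-1)$-cycle $\mathscr T_\chi$, with local coefficients, on the Shimura variety $X_H$ of $B$. It has an Abel--Jacobi class $\AJ(\mathscr T_\chi)$. Its components lie in the intermediate Jacobian of a rank two Hodge structure $W_B^\beta$, where $\beta=\chi_\infty$. G\"artner's proposition then holds with no conjecture.

\begin{Prop}[\ref{signs}]
If $\AJ(\mathscr T_\chi)\neq0$, then $\eta_{K,v}(-1)\varepsilon(\pi_v\times\chi_v,\frac12)=\inv_v(B)$ for all $v\neq\tau_1$, and $\varepsilon(\pi\times\chi,\frac12)=-1$.
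\end{Prop}

Our main results use the usual hypothesis of the theory of Heegner points:
\begin{equation}\tag{JL}
\text{$d$ is odd, or $\pi_v$ is square-integrable at some finite place.}
\end{equation}
It says that $\pi$ occurs on the Shimura curve of an algebra $B'$ whose only split real place is $\tau_1$.

\begin{Thm}[\ref{main}]
Assume \textup{(JL)}. For every $\beta$, the Hodge structure $W_B^\beta$ is isomorphic to the one cut out by $\pi$ on the Shimura curve. If $\chi^2=1$, this isomorphism sends the components of $\AJ(\mathscr T_\chi)$ to Abel--Jacobi classes of Heegner cycles.
\end{Thm}

Suppose that $\pi$ belongs to an elliptic curve $E/F$ with invariant differential $\eta$. The theorem provides holomorphic $r$-forms $\omega$ on $X_H$ whose $\beta$-periods are commensurable with those of $\eta$, and hence Darmon points $P_\chi(\omega)\in E(\C)\otimes\Q$. By analogy with the degree of a modular parametrization, put
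$$\deg\omega=\int_{X_H}|\omega\wedge\bar\omega|\Big/\int_{E(\C)}|\eta\wedge\bar\eta|.$$

\begin{Thm}[\ref{field} and \ref{GZ}]
Assume \textup{(JL)} and $\chi^2=1$. Then $P_\chi(\omega)$ lies in the $\chi$-part of $E(K^{\mathrm{ab}})\otimes\Q$, and
$$\frac{\vol(H_T)^2}{\vol(H)}\cdot\frac{\hat h(P_\chi(\omega))}{\deg\omega}
=\kappa_F\,\frac{L'(\pi\times\chi,\frac12)}{L(\pi,\mathrm{ad},1)}\,\alpha_\chi(\omega).$$
Here $H_T$ is the intersection of $H$ with the torus of $K$, and $\alpha_\chi$ is the product of Waldspurger's local integrals. The constant $\kappa_F>0$ depends only on $F$. It is the constant in the formula of \cite{YZZ} for Heegner points.
\end{Thm}

For quadratic characters and under (JL), this proves G\"artner's Conjecture 5.1.1 modulo torsion and his Conjecture 5.4.4, and it determines the factor in his height formula. We do not prove algebraicity for characters of higher order, or without (JL). The height formula is proved for elliptic curves only.

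The idea of the proof is the following. A quadratic $\chi$ corresponds to a factorization $K=F(\sqrt{ab})$; write $Z_{a,b}$ for the cycle. We detect its class by linking it with an $r$-dimensional torus $Z_{c,b'}$. The linking number is a sum over double cosets, and this sum is unchanged when $b$ and $b'$ are exchanged. For suitable signs, $Z_{a,b'}$ is a Heegner cycle and $Z_{c,b}$ is a closed geodesic on a Shimura curve. Changing the sign of $a$ at $\tau_1$ turns the same identity into a period relation. The height formula comes from the quotient of the two identities.

The comparison is a relative trace formula in the sense of Jacquet \cite{Ja}. It was suggested by the identities between pairs of discriminants in Gross--Kohnen--Zagier \cite{GKZ} and Howard--Shnidman \cite{HS}. Its local part is a form of Hecke's observation \cite{He} that a definite and an indefinite binary theta series can coincide. We use Kudla's weighted cycles \cite{K}, with coefficients as in Funke--Millson \cite{FM}.

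\section{Quaternionic Shimura varieties}

In this section we fix notation and give a formula for the Abel--Jacobi map. Throughout, $1\leq r\leq d$, so that Shimura curves are included.

\subsection{Homology}\label{homology}

Let $G=B^\times/F^\times$, and let $V\subset B$ be the space of trace zero elements. Put $q(x)=x^2$ and $(x,y)=(xy+yx)/2$. Conjugation identifies $G$ with $\mathrm{SO}(V)$. For $j\leq r$ put
$$D_j=\{z\in V_{\tau_j}:z^2=-1\}\simeq\C\smallsetminus\R.$$
The complex structure on the tangent space $z^\perp$ is multiplication by $z$. We label the two sheets by a function $\sgn$. The map $t_j:z\mapsto-z$ is antiholomorphic and commutes with $G$. Set
$$X_H=G(F)\backslash D_1\times\dots\times D_r\times G(\A_f)/H.$$
The level $H$ is always small enough for $G(F)$ to act freely.

Let $2m_j+2$ be the weight of $\pi$ at $\tau_j$. Let $\kk\subset\R$ be a totally real number field containing the Hecke eigenvalues of $\pi$ and, unless all $m_j$ vanish, the fields $\tau_j(F)$. Put $\mathscr V=\bigotimes_{j=1}^d\mathscr V_j$, where $\mathscr V_j$ is the harmonic part of $\mathrm{Sym}^{m_j}(V\otimes_{\tau_j}\kk)$. In weight two, $\mathscr V=\kk$.

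Let $p_j(x)$ be the harmonic projection of $x^{m_j}$, and let $p(x)=\bigotimes p_j(x)$. We normalize the invariant pairings by
\begin{equation}\label{legendre}
\langle p_j(x),p_j(y)\rangle=\tau_j\bigl(Q_{m_j}((x,y),q(x)q(y))\bigr),
\end{equation}
where $Q_m(n,\delta)=\delta^{m/2}P_m(n/\sqrt\delta)\in\Q[n,\delta]$ and $P_m$ is the Legendre polynomial.

A subscript $\R$ means $\otimes_\Q\R$. Chains are compact and have coefficients in $\mathscr V$. Forms have coefficients in $\mathscr V_\R$, so integrals lie in $\kk_\R$. Each real embedding of $\kk$ gives a factor of $\mathscr V_\R$ of the same shape, with the $m_j$ permuted. Analytic identities will be proved one factor at a time.

Consider $\varinjlim_HH_*(X_H,\mathscr V)$, the limit being taken under pull-back of cycles. We use the following consequences of \cite{MS}, of \cite{Ha} when $B=M_2(F)$, and of the Jacquet--Langlands correspondence. The Hecke eigenvalues of $\pi$ occur only in degree $r$, where they cut out a direct summand $M_B$. It is non-zero exactly when $\pi_v$ is square-integrable at all finite places ramified in $B$, which we assume. Then
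$$M_B=\pi_B\otimes_\kk W_B,$$
where $\pi_B$ is a $\kk$-form of the finite part of the transfer of $\pi$ to $G$, and $W_B$ is the regular representation of $\langle t_1,\dots,t_r\rangle$. The intersection pairing is non-degenerate on $M_B^H$, and $M^H_{B,\R}$ is dual to the space of harmonic cusp forms with the eigenvalues of $\pi$.

The complex structure of $D_1$ defines an operator $I$ on forms of degree one in $z_1$. By duality $I$ acts on $W_{B,\R}$. It satisfies $I^2=-1$, anticommutes with $t_1$, and commutes with the other $t_j$.

For a character $\beta$ of $\langle t_2,\dots,t_r\rangle$, the eigenspace $W_B^\beta$ has dimension two over $\kk$. The operator $I$ makes it a Hodge structure, of types $(m_1,-m_1-1)$ and $(-m_1-1,m_1)$ at the given embedding of $\kk$. An \emph{isomorphism} between two such spaces is a $\kk$-linear bijection commuting with $I$ and $t_1$. If it exists, it is unique up to $\kk^\times$. Indeed an automorphism is diagonal on the two eigenlines of $t_1$, and $I$ exchanges these lines. We write $J(W)=W_\R/W$ for the intermediate Jacobian modulo torsion.

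\subsection{The Abel--Jacobi map}

The homology of $X_H$ and the space of $L^2$ harmonic forms are finite-dimensional. By strong multiplicity one, some polynomial $\Theta$ over $\kk$ in the Hecke operators $T_v$ acts on both as the projector to the $\pi$-part. We may avoid any finite set of places, and use one $\Theta$ for finitely many varieties.

If $Z$ is an $(r-1)$-cycle, then $\Theta Z=\partial\Delta$ for some chain $\Delta$. Integration of harmonic forms over $\Delta$ defines
$$\AJ(Z)\in J(M_B)=\pi_B\otimes_\kk J(W_B).$$
This does not depend on the choices, because $\Theta'\Delta-\Theta\Delta'$ is a cycle for any second choice $(\Theta',\Delta')$. The map $\AJ$ is linear and commutes with $G(\A_f)$ and with the $t_j$.

Give $\mathscr V_\R$ its admissible metric. Write $\mathrm d=\mathrm d_1+\mathrm d_2$, where $\mathrm d_1$ acts on $z_1$ and $\mathrm d_2$ on the other variables. Everything is locally a product, so the Laplacian is $\Box=\Box_1+\Box_2$, with $\Box_i=\mathrm d\mathrm d_i^*+\mathrm d_i^*\mathrm d$.

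\begin{lem}\label{heat}
Let $\omega$ be a smooth, closed, compactly supported $r$-form of degree one in $z_1$. Let $\omega^{\mathrm h}$ be its $L^2$ harmonic projection.
\begin{enumerate}
\item If $\partial\Delta=Z$ and $z_1$ is constant on each simplex of $Z$, then
$$\int_\Delta\omega^{\mathrm h}=\int_\Delta\omega-\lim_{s\to\infty}\int_Z\int_0^s\mathrm d_1^*e^{-t\Box_1}\omega\,dt.$$
\item If $Y$ is an $r$-cycle, then $\int_Y\omega^{\mathrm h}=\int_Y\omega$ and $\int_YI\omega^{\mathrm h}=\lim_{s\to\infty}\int_YIe^{-s\Box_1}\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
By Kuga's lemma \cite[Chapter II]{BW}, the $\Box_i$ are Casimir operators on $L^2(G(F)\backslash G(\A)/H)$, up to sign and additive constants. They are therefore commuting non-negative self-adjoint operators. They commute with $\mathrm d$ and $I$, and preserve the degree in $z_1$.

By the spectral theorem, $e^{-s\Box_1}\omega$ tends to a form $\omega_1\in\ker\Box_1$, and $e^{-s\Box_2}\omega_1$ tends to $\omega^{\mathrm h}$. These limits hold in $L^2$ after applying any power of $\Box$, hence locally in $C^\infty$. Moreover
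$$\omega-e^{-s\Box_1}\omega=\mathrm d\int_0^s\mathrm d_1^*e^{-t\Box_1}\omega\,dt,\qquad
\omega_1-e^{-s\Box_2}\omega_1=\mathrm d\int_0^s\mathrm d_2^*e^{-t\Box_2}\omega_1\,dt.$$
The second primitive has degree one in $z_1$, so it vanishes on $Z$. Stokes' theorem gives (1) and the first part of (2).

The form $I\omega_1$ lies in $\ker\Box_1$, so it is $\mathrm d_1$-closed. It is $\mathrm d_2$-closed because $\omega_1$ is. The second homotopy, applied to $I\omega_1$, gives $\int_YI\omega_1=\int_YI\omega^{\mathrm h}$.
\end{proof}

\section{Toric orbits}

\subsection{Darmon's cycles and the invariants of $B$}

Let $x\in V$ generate a quadratic field $K$, and let $T=K^\times/F^\times$ be its stabilizer. For $j\leq r$ with $\tau_j(q(x))>0$, let $D_j(x)=x^\perp\cap D_j$. This is a pair of geodesics, which we orient by the flow of $\exp(sx)$. It is invariant under $t_j$ as an oriented cycle. If $\tau_1(q(x))<0$, put
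$$z_x=x/\sqrt{-\tau_1(q(x))},\qquad D_1(x)=[z_x]-[-z_x].$$
In all cases $D_j(-x)=-D_j(x)$.

Assume that $q(x)$ is negative at $\tau_1$ and positive at $\tau_2,\dots,\tau_r$. Then $\mathscr T=\{z_x\}\times D_2(x)\times\dots\times D_r(x)$ is an orbit of $T(F\otimes\R)$. Let $\chi$ be a character of finite order of $T(\A)/T(F)$. After choosing a base component, we view $\chi_\infty$ as a function on $\mathscr T$.

Let $f$ be a right $H$-invariant function on $G(\A_f)$, compactly supported modulo $T(\A_f)$, with $f(tg)=\chi(t)f(g)$. The section $\chi_\infty(z)f(g)p(x)$ on $T(F)\backslash\mathscr T\times G(\A_f)/H$ defines a compact $(r-1)$-cycle on $X_H$, after extension of scalars to $\C$. We call it $\mathscr T_\chi$ when $f$ is supported on $T(\A_f)H$ and $f(1)=1$. The involutions $t_2,\dots,t_r$ act on it through $\beta=\chi_\infty$.

In weight two, $\mathscr T_\chi$ and its translates are the $\chi$-weighted sums of the tori of \cite[\S4]{G}. For $r=1$ they are sums of CM points carrying the Hodge classes $p(x)$, that is, \emph{Heegner cycles}, and $\AJ$ is the usual Abel--Jacobi map.

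The theorem of Waldspurger, Tunnell and Saito \cite{W1,T,Sa} states that $\mathrm{Hom}_{T(F_v)}(\pi_{B,v}\otimes\chi_v,\C)$ has dimension at most one, and is non-zero exactly when
\begin{equation}\label{local}
\eta_{K,v}(-1)\,\varepsilon(\pi_v\times\chi_v,\tfrac12)=\inv_v(B)\in\{\pm1\}.
\end{equation}

\begin{prop}\label{signs}
If $\AJ(\mathscr T_\chi)$ is non-zero in $J(M_B)\otimes_\kk\C$, then \eqref{local} holds for all $v\neq\tau_1$, and $\varepsilon(\pi\times\chi,\frac12)=-1$. The same is true for the cycle attached to any $f$.
\end{prop}

\begin{proof}
Compose $\AJ$ with a suitable linear form on the abstract vector space $J(W_B)\otimes_\kk\C$. We obtain a non-zero equivariant map from the compact induction of $\chi$ to $\pi_B\otimes\C$. Frobenius reciprocity gives \eqref{local} at all finite places. At a real place the root number is $1$, so \eqref{local} holds at $\tau_2,\dots,\tau_d$ and fails at $\tau_1$. The product formula gives the global sign.
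\end{proof}

\subsection{Quadratic characters}

For $a\in F^\times$ let $\chi_a$ be the character of $F(\sqrt a)/F$. Write $L(a)$, $L'(a)$ and $\varepsilon(a)$ for the central value, the central derivative and the root number of $\pi\otimes\chi_a$. Our $L$-functions have no archimedean factors unless we say otherwise. Put
$$s_v(a)=\chi_{a,v}(-1)\,\varepsilon(\pi_v\otimes\chi_{a,v},\tfrac12),\qquad\text{so that}\quad\varepsilon(a)=\prod_vs_v(a).$$

If $\chi^2=1$, then $\chi$ is Galois invariant and factors through the norm. So we can write $q(x)=ab$ with $\chi=\chi_a\circ\nr=\chi_b\circ\nr$. Condition \eqref{local} at the finite places becomes
\begin{equation}\label{ab}
s_v(a)s_v(b)=\inv_v(B)\qquad\text{for all }v\nmid\infty.
\end{equation}

We shall use three known results.

\smallskip\noindent
(A) \emph{Twists} \cite{W2,FH}. The function $s_v$ equals $1$ if $\pi_v$ is unramified, and takes both values if $\pi_v$ is square-integrable. At $\tau_j$ it is $(-1)^{m_j+1}\sgn\tau_j(a)$. Prescribe square classes at a finite set of places containing the real places and those where $\pi$ ramifies, with $\prod s_v=1$. Then some $a$ in these classes has $L(a)\neq0$.

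\smallskip\noindent
(B) \emph{The normalizer} \cite[Theorem 4]{P}. The non-trivial element of the normalizer of $T(F_v)$ acts on $\mathrm{Hom}_{T(F_v)}(\pi_{B,v}\otimes(\chi_b\circ\nr),\C)$ by $\inv_v(B)\,\varepsilon(\pi_v\otimes\chi_{b,v},\frac12)$.

\smallskip\noindent
(C) \emph{Waldspurger's formula} \cite{W1}, \cite[Theorem 1.4]{YZZ}. Use the local Tamagawa measures of \cite[\S1.6]{YZZ}, for which $G$ and $T$ have covolumes $2$ and $2L(\eta_K,1)$, with the complete $L$-function. Put
$$\alpha_v(\varphi_v)=\frac{L(\eta_{K,v},1)L(\pi_v,\mathrm{ad},1)}{\zeta_v(2)L(\pi_v\times\chi_v,\frac12)}\int_{T(F_v)}\frac{(t\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)}\chi_v(t)\,dt.$$
For a pure tensor $\varphi$ in the transfer of $\pi$, the ratio $|\int_{T(F)\backslash T(\A)}\varphi\chi|^2/(\varphi,\varphi)$ is an absolute constant times
$$\frac{\zeta_F(2)L(\pi\times\chi,\frac12)}{L(\pi,\mathrm{ad},1)}\prod_v\alpha_v(\varphi_v),$$
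with complete $L$-functions. The function $\alpha_v$ is non-negative, and it is non-zero exactly when \eqref{local} holds.

\smallskip
We need one value of $\alpha_v$. Suppose that $v\nmid2D_F$, that $\pi_v$ is unramified, that $b$ is a unit, and that $\varphi_v$ is fixed by the units of a maximal order containing $\mathcal O_{K_v}$. Write $N_v$ for the norm of $v$. Then
\begin{equation}\label{unram}
\alpha_v(\varphi_v)=\vol(\mathcal O_{K_v}^\times/\mathcal O_{F_v}^\times)=
\begin{cases}1&\text{if $K_v$ is unramified,}\\N_v^{-1/2}&\text{otherwise.}\end{cases}
\end{equation}
The first case is part of (C). In the second, let $\nu^{\pm1}$ be the Satake parameters of $\pi_v\otimes\chi_b$. A uniformizer of $K_v$ moves the vertex of the Bruhat--Tits tree to a neighbour. So the integral is the volume in \eqref{unram} times
$$1+\frac{N_v^{1/2}(\nu+\nu^{-1})}{N_v+1}=\frac{(1+\nu N_v^{-1/2})(1+\nu^{-1}N_v^{-1/2})}{1+N_v^{-1}},$$
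and this is the inverse of the quotient of $L$-factors.

\subsection{Weighted cycles}

The function
$$\sigma_b(z,g)=\chi_b(\nr g)\prod_{j\leq r,\ \tau_j(b)<0}\sgn(z_j)$$
is $G(F)$-invariant, and is locally constant on $X_H$ for small $H$. Call $(a,b)$ \emph{admissible} if $ab$ is a non-square, is represented by $V$, and is positive at $\tau_2,\dots,\tau_r$. For a $\kk$-valued Schwartz function $\phi$ on $V(\A_f)$, the locally finite sum
$$Z_{a,b}(\phi)=\sigma_b\sum_{x\in V,\ q(x)=ab}\phi(g^{-1}x)\,D_1(x)\times\dots\times D_r(x)\otimes p(x)$$
descends to a compact cycle on $X_H$. Each $t_j$ acts on it by $\sgn\tau_j(a)$.

If $\tau_1(ab)>0$, it is an $r$-cycle, and we let $\cl Z_{a,b}(\phi)$ be its class in $M_B$. If $\tau_1(ab)<0$, it is an $(r-1)$-cycle, and we put $\cl=\AJ$. In the second case, the decomposition of $\mathscr T_\chi$ under $t_1$ is
\begin{equation}\label{half}
2\mathscr T_\chi=\pm Z_{a,b}(\mathbf 1_{Hx})\pm Z_{b,a}(\mathbf 1_{Hx}).
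\end{equation}
Here $\mathbf 1_{Hx}$ is extended arbitrarily off the quadric $q=ab$.

\begin{lem}\label{line}
Let $(a,b)$ be admissible.
\begin{enumerate}
\item The classes $\cl Z_{a,b}(\phi)$ vanish unless \eqref{ab} holds and $\varepsilon(b)=1$.
\item If \eqref{ab} holds, then $\cl Z_{a,b}(\phi)=\xi_{a,b}(\phi)\otimes P_{a,b}$. Here $\xi_{a,b}$ is a linear map onto $\pi_B$, and $P_{a,b}$ is an element of $W_B$ or of $J(W_B)$, determined up to $\kk^\times$.
\item If \eqref{ab} holds and $\tau_1(ab)>0$, then $P_{a,b}\neq0$ if and only if $L(a)L(b)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The class depends only on the restriction of $\phi$ to the adelic quadric, which is $G(\A_f)/T(\A_f)$. It is equivariant up to the twist $\chi_b\circ\nr$. By Frobenius reciprocity, the maps to $\pi_B$ with these two properties form a line $\kk\xi_{a,b}$ if \eqref{ab} holds, and vanish otherwise. Composing with all linear forms on $W_B$ or $J(W_B)$ gives (2) and the first condition in (1).

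Replacing $\phi(x)$ by $\phi(-x)$ multiplies the cycle by $(-1)^{r+\sum m_j}$. By (B), it multiplies $\xi_{a,b}(\phi)$ by
$$\prod_{v\nmid\infty}\inv_v(B)\,\varepsilon(\pi_v\otimes\chi_{b,v},\tfrac12)=(-1)^{d-r}(-1)^{d+\sum m_j}\varepsilon(b).$$
This completes (1).

For (3), the cycle is an eigenvector of the $t_j$, so its class is detected by holomorphic forms. Their integrals are toric periods of vectors which have lowest weight at the split real places and are $T$-invariant at the others. The archimedean integrals in (C) are non-zero multiples of $\int\cosh(s)^{-2m_j-2}ds$, or are volumes. So (C) gives (3).
\end{proof}

Fix a lattice $\mathscr L\subset V$. Let $S$ be a finite set of finite places, outside which $\pi$ is unramified, $\mathscr L$ is self-dual, and $2D_F$ is a unit. For $v\notin S$, the lattice $\mathscr L_v$ is the trace zero part of a maximal order of $M_2(F_v)$. Say that $\phi$ is \emph{standard outside $S$} if $\phi=\phi_S\otimes\bigotimes_{v\notin S}\mathbf 1_{\mathscr L_v}$. For a finite idele $\lambda$ put $\phi^\lambda(x)=\phi(\lambda^{-1}x)$.

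The next lemma attaches an $r$-cycle to a Darmon cycle.

\begin{lem}\label{companion}
Let $(a,b)$ be admissible, with $\tau_1(ab)<0$. Assume \eqref{ab}, and that $a,b$ are units outside $S$. Let $a^*/a$ be negative at $\tau_1$, and a square at the other real places and at $S$. Assume that $a^*b$ is not a square. Choose $\lambda$ such that
$$\lambda_v^2=a^*/a\quad(v\in S),\qquad\mathrm{ord}_v(a^*\lambda_v^{-2})\in\{0,1\}\quad(v\notin S).$$
Then there is $\gamma\in W_B$ such that $\cl Z_{a^*,b}(\phi^\lambda)=\xi_{a,b}(\phi)\otimes\gamma$ for all $\phi$ standard outside $S$. If $L(a^*)L(b)\neq0$, then $\gamma\neq0$.
\end{lem}

\begin{proof}
The pair $(a^*,b)$ is admissible and satisfies \eqref{ab}. Consider the two maps $\phi_S\mapsto\xi_{a,b}(\phi)$ and $\phi_S\mapsto\xi_{a^*,b}(\phi^\lambda)$. Both depend only on the restriction of $\phi_S$ to $q=ab$. They have the same equivariance and take values in $\bigotimes_{v\in S}\pi_{B,v}$. So they are proportional, by local multiplicity one.

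For $v\notin S$, the vectors of $\mathscr L_v$ on which $q$ has a given value, of valuation $0$ or $1$, form one orbit under $\mathrm{PGL}_2(\mathcal O_v)$: each is conjugate to a companion matrix. Each of them generates a maximal quadratic order. By \eqref{unram}, the invariant linear form is non-zero on the spherical vector. Hence both maps are non-zero, and Lemma \ref{line} applies.
\end{proof}

\section{Comparison of two quaternion algebras}

In this section we fix $b,b',c\in F^\times$ such that $e=b'/b$ is negative exactly at $\tau_2,\dots,\tau_r$. We assume that $(c,b')$ is admissible for $B$ and that $\tau_1(cb')>0$. Fix $y\in V$ with $q(y)=cb'$. From now until the end of the section, $T$ is the stabilizer of $y$.

Let $B'$ run over the quaternion algebras whose only split real place is $\tau_1$ and whose trace zero space $V'$ contains a vector $y'$ with $q(y')=cb$. Fix such a $y'$ in each, with stabilizer $T'$. On these tori we use the measures giving volume $1$ to the maximal compact subgroups.

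The plane $U=y^\perp$ is a line over $F(y)$, on which $q$ is a multiple of the norm and $t\in T$ acts by $t/\bar t$. The same holds for $U'=y'^\perp$. Write $u,u'$ for the components of $x\in V$ and $x'\in V'$ in these planes. Over $F$ or $F_v$, say that $x$ and $x'$ \emph{correspond} if
$$(x,y)=(x',y'),\qquad q(u')=e\,q(u)\neq0.$$
In that case $q(x')=e\,q(x)$. The torus $T$ acts simply transitively on the vectors with given $(x,y)$ and given $q(u)\neq0$.

\subsection{The transfer factor}

The form $eq(u)-q(u')$ on $U\oplus U'$ has discriminant $e$. If it is anisotropic over $F$, no rational vectors correspond, and we discard $B'$. Otherwise it is similar to the determinant on binary hermitian forms over $F[X]/(X^2-e)$. Fix a similitude.

If $e$ is a square in $F_v$, put $\Omega_v=1$. In this case the form is split, so $U'_v\simeq U_v$ and $B'_v\simeq B_v$. Otherwise a non-zero isotropic vector $w$ over $F_v$ is a hermitian form of rank one. We let $\Omega_v(w)$ be the value of $\chi_{e,v}$ at any non-zero number which $w$ represents.

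\begin{lem}\label{factor}
The function $\Omega_v$ is locally constant, and $\prod_v\Omega_v(w)=1$ for rational $w$. It satisfies
$$\Omega_v(\lambda w)=\chi_{e,v}(\lambda)\Omega_v(w),\qquad
\Omega_v(tu,t'u')=\chi_{e,v}(\nr t\,\nr t')\,\Omega_v(u,u').$$
If $v\nmid2$ and $e$ is a unit, it is constant on the primitive isotropic vectors of a self-dual lattice. For a global lattice this constant is $1$ at almost all places.
\end{lem}

\begin{proof}
Local constancy, homogeneity and the product formula follow from the definition. For two forms $w_i=\lambda_i\,l_i\bar l_i$, the determinant of $w_1+w_2$ is $\lambda_1\lambda_2$ times the norm of $\det(l_1,l_2)$. Hence $\Omega_v(w_1)\Omega_v(w_2)=\chi_{e,v}(\det(w_1+w_2))$ when this determinant is non-zero.

Let $s_z$ be the reflection in $z$, and write $w-s_zw=\mu z$. Then $\det(w+s_zw)=-\mu^2\det z$. So
$$\Omega_v(s_zw)=\chi_{e,v}(-\det z)\,\Omega_v(w)$$
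when $\mu\neq0$, and by density for all $w$. Thus the special orthogonal group multiplies $\Omega_v$ by $\chi_{e,v}$ of the spinor norm. The spinor norm of $t\in T$ is $\nr t$.

The special orthogonal group of a self-dual lattice has unit spinor norms and is transitive on primitive isotropic vectors. Finally, at almost all places a global lattice is the lattice of integral hermitian forms, which contains $\mathrm{diag}(1,0)$.
\end{proof}

\subsection{Transfer of Schwartz functions}

For a finite place $v$ and $q(u)\neq0$, put
$$O(x,\phi)=\int_{T(F_v)}\phi(t^{-1}x)\,\chi_{e,v}(\nr t)\,dt,$$
and similarly on $V'$. Say that $\phi'$ is a \emph{transfer} of $\phi$ if, whenever $q(u')\neq0$,
\begin{equation}\label{transfer}
O(x',\phi')=\begin{cases}\Omega_v(u,u')\,O(x,\phi)&\text{if $x'$ corresponds to some $x$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
By Lemma \ref{factor}, the right side does not depend on $x$. The same lemma shows that $\chi_{e,v}(\lambda)\phi'^\lambda$ is then a transfer of $\phi^\lambda$.

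\begin{prop}\label{exist}
Every $\kk$-valued Schwartz function on $V_v$ has a $\kk$-valued transfer.
\end{prop}

\begin{proof}
The coordinate $(x,y)$ is only a parameter, so we may work on $U_v$ and $U'_v$. If $e$ is a square, we transport $\phi$ by an isometry $(U_v,eq)\simeq(U'_v,q)$.

Assume that $e$ is not a square, and let $f(u')$ be the right side of \eqref{transfer}. It is locally constant on $q(u')\neq0$, transforms under $T'$ by $\chi_e\circ\nr$, and vanishes for large $q(u')$. The set $q(u')\neq0$ is a locally trivial $T'(F_v)$-torsor over an open and closed subset of $F_v^\times$. So any such function which also vanishes for small $q(u')$ is an orbital integral. It remains to match $f$ for small $q(u')$.

On a split plane, take coordinates with $q=u_1u_2$. For small $\delta$,
\begin{equation}\label{germ}
O((1,\delta),\phi)=\int_{F_v^\times}\phi(t^{-1},t\delta)\chi_e(t)\,d^\times t=A_1+A_2\,\chi_e(\delta),
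\end{equation}
with constants $A_i\in\kk$. Indeed the two ends of the hyperbola contribute a constant and a multiple of $\chi_e(\delta)$. The part near the origin contributes $0$ if $\chi_e$ is ramified, and an alternating sum of the stated form otherwise. All pairs $(A_1,A_2)$ occur, as one sees from small neighbourhoods of $(1,0)$ and $(0,1)$.

The tori cannot both be split, so there are three cases.
\begin{itemize}
\item \emph{Neither torus is split.} Then $\chi_e\circ\nr$ is non-trivial on the compact group $T(F_v)$. So $O(u,\phi)=0$ for small $u$, and $f$ vanishes near $0$.
\item \emph{$T$ is split.} Then $F_v(y')=F_v(\sqrt e)$, so $\chi_e\circ\nr$ is trivial on $T'$ and $\chi_e(q(u'))$ is constant. For small $u'$ take $u=(1,q(u')/e)$. Then $\Omega_v(u,u')=\Omega_v((1,0),0)$. By \eqref{germ}, $f$ is constant near $0$. It is matched by a multiple of the characteristic function of a ball.
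\item \emph{$T'$ is split.} Then $F_v(y)=F_v(\sqrt e)$. For $u'=(1,\delta)$, the existence of a corresponding $u$ depends only on $\chi_e(\delta)$. For small $\delta$, both $O(u,\phi)$ and $\Omega_v(u,u')$ are constant. So $f$ has a germ of the form \eqref{germ}.\qedhere
\end{itemize}
\end{proof}

\begin{prop}\label{FL}
Assume that $v\nmid2$, that $b,b',c$ are units at $v$, and that $\mathscr L_v$ is self-dual and contains $y$. If $B'_v$ is ramified, then $0$ is a transfer of $\mathbf 1_{\mathscr L_v}$. Otherwise $\pm\mathbf 1_{\mathscr L'_v}$ is a transfer, for any self-dual lattice $\mathscr L'_v$ containing $y'$.

If $\phi'$ denotes this transfer and $\varpi$ is a uniformizer, then $\chi_e(\varpi)^nT_v^n\phi'$ is a transfer of $T_v^n\mathbf 1_{\mathscr L_v}$ for all $n\geq0$.
\end{prop}

\begin{proof}
The lattice is the sum of $\mathcal O_vy$ and a self-dual lattice in $U_v$. The first assertion is clear if $e$ is a square. Otherwise exactly one of the two planes is split.

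On the split plane, the orbital integral of the lattice at $(1,\delta)$ is $\sum_{i=0}^{\mathrm{ord}\,\delta}(-1)^i$. This is $1$ if $\mathrm{ord}\,\delta$ is even and non-negative, and $0$ otherwise. On a non-split unimodular plane, $q$ has even valuation, and the orbital integral is $1$ or $0$ according as $q$ is integral or not. When the integrals are non-zero, the resulting vector $(u,u')$ is primitive, so $\Omega_v$ is constant. If $B'_v$ is ramified, then $q(u')$ has odd valuation and the right side of \eqref{transfer} vanishes. This proves the first assertion.

The value $T_v\mathbf 1_{\mathscr L_v}(x)$ counts the neighbouring maximal orders which contain $x$. It is $N_v+1$ if $x\in\varpi\mathscr L_v$, and $1+\bigl(\frac{q(x)}v\bigr)$ if $x$ is primitive. It is $1$ if $\varpi x$ is primitive and $q(x)$ is integral, and $0$ in all other cases. Thus $T_v\mathbf 1_{\mathscr L_v}=A\mathbf 1_{\mathscr L_v}$, where
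$$A\phi(x)=\mathbf 1_{\mathcal O_v}(q(x))\Bigl(\phi(\varpi x)+\Bigl(\frac{q(x)}v\Bigr)\phi(x)+N_v\,\phi(x/\varpi)\Bigr).$$
Since $A$ commutes with $G(F_v)$, we get $T_v^n\mathbf 1_{\mathscr L_v}=A^n\mathbf 1_{\mathscr L_v}$, and likewise on $V'$. Under transfer, each of the three terms of $A$ is multiplied by $\chi_e(\varpi)$. For the outer terms this is the homogeneity of $\Omega_v$. For the middle term it follows from $q(x')=eq(x)$.
\end{proof}

\subsection{The global identity}

Let $\rho$ be a smooth odd function on $\R$, equal to $\frac12$ on $[\epsilon,\infty)$. For $j\leq r$ put
$$\theta_j(y)=\mathrm d\,\rho\bigl((z_j,y)/\sqrt{\tau_j(q(y))}\bigr).$$
Up to a universal sign, this is a Thom form of $D_j(y)$. Put $\mu_0(y)=\theta_1(y)\otimes p_1(y)$. Let $\mu$ be $\mu_0$ or one of the forms
\begin{equation}\label{kernels}
\int_0^s\mathrm d_1^*e^{-t\Box_1}\mu_0\,dt,\qquad Ie^{-s\Box_1}\mu_0
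\end{equation}
on $D_1$. Define a form on $X_H$ by
$$\omega[\mu]=\vol(T(\A_f)\cap H)\,\sigma_{b'}\sum_{y_1\in G(F)y}\mathbf 1_{Hy}(g^{-1}y_1)\,\mu(y_1)\wedge\bigwedge_{j=2}^r\theta_j(y_1)\otimes\bigotimes_{j=2}^dp_j(y_1).$$
The forms \eqref{kernels} have Gaussian decay in the distance to $D_1(y)$, while the number of terms grows at most exponentially in that distance. So the series converges absolutely and locally uniformly. The heat operator acts by convolution in $z_1$, and therefore commutes with the summation.

The form $\omega[\mu_0]$ is closed and compactly supported. It is a non-zero rational multiple of a Thom form of $Z_{c,b'}(\mathbf 1_{Hy})$. These forms are compatible with push-forward in $H$, so integration defines a linear form
$$\ell_B:M_B\longrightarrow\kk.$$
The translates of the functions $\mathbf 1_{Hy}$ span all test functions on the quadric. Hence, by Lemma \ref{line}, $\ell_B\neq0$ if and only if $(c,b')$ satisfies \eqref{ab} and $L(c)L(b')\neq0$. As each $t_j$ reverses the orientation of $X_H$, the form $\ell_B$ factors through the component where every $t_j$ acts by $-\sgn\tau_j(c)$.

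We define $\omega'[\mu]$ and $\ell_{B'}$ in the same way from $y'$ and $\sigma_b$, with $\ell_{B'}=0$ if $M_{B'}=0$. Cycles for $B'$ are denoted by $Z'$.

\begin{theorem}\label{compare}
Let $\phi$ be standard outside $S$, and assume that the hypotheses of Proposition \ref{FL} hold outside $S$. Then there are Schwartz functions $\phi_{B'}$, standard outside $S$ and zero for almost all $B'$, with the following properties. Let $(a,b)$ be admissible.
\begin{enumerate}
\item Assume $\tau_1(ab)<0$. Assume that at some finite place $v_0$ the algebra $B$ is split, $e$ is a square, and the Hilbert symbol $(ab,cb')_{v_0}$ is $-1$. Then in $\kk_\R/\kk$,
$$\ell_B\bigl(\AJ\,Z_{a,b}(\phi)\bigr)=\sum_{B'}\ell_{B'}\bigl(\AJ\,Z'_{a,b'}(\phi_{B'})\bigr).$$
\item Assume that $\tau_1(ab)>0$ and that $abcb'$ is not a square. Then in $\kk_\R$, for every finite idele $\lambda$,
$$\ell_B\bigl(I\cl Z_{a,b}(\phi^\lambda)\bigr)=\chi_e(\lambda)\sum_{B'}\ell_{B'}\bigl(I\cl Z'_{a,b'}(\phi_{B'}^\lambda)\bigr).$$
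\end{enumerate}
\end{theorem}

\begin{proof}
Propositions \ref{exist} and \ref{FL} give an adelic transfer $\phi'$ for each $B'$. It is zero if $B'$ ramifies at a finite place outside $S$. Otherwise it is standard outside $S$, for a lattice containing $y'$ and self-dual outside $S$.

\smallskip\noindent\emph{Unfolding.}
Let $\mu$ be the first form of \eqref{kernels} in case (1), and the second in case (2). In both cases $abcb'$ is not a square, so $q(u)\neq0$ for every $x$ with $q(x)=ab$. The stabilizer of the pair $(x,y)$ is then trivial. Since $\sigma_b\sigma_{b'}=\sigma_e$, we obtain
\begin{equation}\label{unfold}
\int_{Z_{a,b}(\phi)}\omega[\mu]=\sum_{x}O(x,\phi)\int_{D_1(x)}\langle p_1(x),\mu(y)\rangle\;\prod_{j=2}^r\iota_j(x)\prod_{j=2}^d\langle p_j(x),p_j(y)\rangle.
\end{equation}
Here $x$ runs over the $T(F)$-orbits with $q(x)=ab$, the orbital integral is over $T(\A_f)$, and $\iota_j(x)=\int_{D_j(x)}\sgn(z_j)\theta_j(y)$. The same formula holds for $B'$, without the factors $\iota_j$.

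\smallskip\noindent\emph{The places $\tau_2,\dots,\tau_r$.}
The geodesics of $x$ and $y$ cross exactly when $\tau_j(q(u))>0$. If they do not cross, then $\iota_j(x)=0$. If they cross, each sheet contributes the same number $\pm1$, because $\sgn$ and $\rho$ are both odd. Thus $\iota_j=\pm2$ on the set $q(u)>0$, and it takes opposite values on the two components of this set.

The plane $U'_{\tau_j}$ is negative definite. So the set of corresponding pairs over $\R$ also has two components, exchanged by $-1$. As $\tau_j(e)<0$, the function $\Omega_{\tau_j}$ is odd. Hence $\iota_j=\pm2\Omega_{\tau_j}$, with a sign independent of $x$ and $a$. At the other real places $\Omega_{\tau_j}=1$. The product formula gives, for corresponding rational vectors,
$$O(x,\phi)\prod_{j=2}^r\iota_j(x)=O(x',\phi_{B'}),\qquad\text{where }\phi_{B'}=\pm2^{r-1}\phi'.$$

\smallskip\noindent\emph{The other archimedean factors.}
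We have $q(x)q(y)=q(x')q(y')$. By \eqref{legendre}, the last product in \eqref{unfold} is the same for $B$ and $B'$.

At $\tau_1$, the pairs $(x,y)$ and $(x'/\sqrt e,\sqrt e\,y')$ have the same non-degenerate Gram matrix. So an isomorphism of algebras $B_{\tau_1}\simeq B'_{\tau_1}$ carries one pair to the other. Both $p_1$ and $\mu$ are compatible with such isomorphisms and are homogeneous of degree $m_1$. The integrals over $D_1(x)$ and $D_1(x')$ therefore agree.

\smallskip\noindent\emph{The orbits.}
Suppose that $x$ contributes to \eqref{unfold}. Then $cb$ and $eq(u)$ are negative at $\tau_2,\dots,\tau_d$, and $cb$ is positive at $\tau_1$. So $x$ corresponds to exactly one orbit in exactly one of our algebras, namely $B'=(cb,eq(u))$.

Conversely, suppose that $O(x',\phi_{B'})\neq0$. By \eqref{transfer}, $U$ represents $q(u')/e$ at every finite place. It does so at $\tau_1,\dots,\tau_r$, where it is split, and at the other real places, where the signs agree. By the Hasse--Minkowski theorem, $x'$ corresponds to a rational $x$. We have proved
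\begin{equation}\label{geometric}
\int_{Z_{a,b}(\phi)}\omega[\mu]=\sum_{B'}\int_{Z'_{a,b'}(\phi_{B'})}\omega'[\mu].
\end{equation}
The same proof applies to $\phi^\lambda$ and $\chi_e(\lambda)\phi_{B'}^\lambda$.

\smallskip\noindent\emph{Projection to $\pi$.}
Take all levels maximal outside $S$. For $v\notin S$ we have
$$T_vZ_{a,b}(\phi)=\chi_b(\varpi)Z_{a,b}(T_v\phi),$$
and likewise for $Z'_{a,b'}$ with $\chi_{b'}=\chi_b\chi_e$. By Proposition \ref{FL}, identity \eqref{geometric} remains true when one polynomial in these $T_v$ is applied to all the cycles. We apply $\Theta^2$, where $\Theta$ is a common projector. In case (2), we let $s\to\infty$ and use Lemma \ref{heat}(2).

In case (1), write $Z=Z_{a,b}(\phi)$, $\Theta Z=\partial\Delta_0$ and $\Delta=\Theta\Delta_0$. The Hecke operators are self-adjoint, so $\int_\Delta\omega[\mu_0]^{\mathrm h}$ represents $\ell_B(\AJ\,Z)$.

A common point of $\Theta^2Z$ and $Z_{c,b'}(\mathbf 1_{Hy})$ would give orthogonal vectors with squares $ab$ and $cb'$. Then $B=(ab,cb')$, which is impossible at $v_0$. So these compact cycles are disjoint. The same holds for each $B'$, because $e$ is a square at $v_0$ and $B'_{v_0}\simeq B_{v_0}$.

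Choose $\epsilon$ so small that, on each of the finitely many varieties, the tube supporting the Thom form misses $\partial\Delta$. Then $\int_\Delta\omega[\mu_0]$ is a rational multiple of an intersection number, so it lies in $\kk$. Lemma \ref{heat}(1) and \eqref{geometric} now give (1).
\end{proof}

\section{Generalized Darmon's points}

From now on we assume (JL). We fix an algebra $B'$ whose only split real place is $\tau_1$ and for which $M_{B'}\neq0$. Primed symbols refer to its Shimura curve.

\subsection{The main theorem}

By \eqref{half}, the following theorem describes $\AJ(\mathscr T_\chi)$ for all quadratic $\chi$.

\begin{theorem}\label{main}
For every $\beta$ there is an isomorphism $\Psi_\beta:W_B^\beta\to W_{B'}$. Let $(a,b)$ be admissible with $\tau_1(ab)<0$, and let $\beta$ be given by the signs of $a$.
\begin{enumerate}
\item The classes $\AJ\,Z_{a,b}(\phi)$ vanish unless \eqref{ab} holds and $L(b)\neq0$.
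\item Assume these two conditions. There is $b'$ such that $ab'$ is totally negative, $(a,b')$ satisfies \eqref{ab} for $B'$, and $L(b')\neq0$. For every such $b'$,
$$\Psi_\beta(P_{a,b})\in\kk^\times P'_{a,b'},$$
where $P'_{a,b'}$ is the class of the Heegner cycles for the CM field $F(\sqrt{ab'})$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{line}, we may assume \eqref{ab} and $\varepsilon(b)=1$. The product formula then gives $\varepsilon(a)=-1$.

\smallskip\noindent\emph{Auxiliary twists.}
The conditions on $b'$ are $s_v(b')=s_v(a)\inv_v(B')$ at finite places and $s_v(b')=-s_v(a)$ at real places. They can be met locally, since $\pi_v$ is square-integrable where $B'$ ramifies. They give
$$\varepsilon(b')=(-1)^{d-1}(-1)^d\varepsilon(a)=1.$$
So $b'$ exists by (A). The quotient $e=b'/b$ is negative exactly at $\tau_2,\dots,\tau_r$.

Choose a place $v_0\nmid2$ where $\pi$ is unramified, where $a,b,b'$ are units, and where $ab$ and $ab'$ are both non-squares. It exists by Chebotarev's theorem, and $e$ is a square there. By (A) there is $c$ with
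$$s_v(c)=s_v(b')\inv_v(B)\ \text{ for all }v,\qquad\mathrm{ord}_{v_0}(c)\text{ odd},\qquad L(c)\neq0.$$
Then $cb'$ is positive at $\tau_1,\dots,\tau_r$, and is a non-square at $v_0$ and wherever $B$ ramifies. So Section 4 applies, and $(ab,cb')_{v_0}=-1$.

The form $\ell_B$ is non-zero on the component of $M_B$ with the signs of $a$. Let $w$ be a basis of that component of $W_B$. Choose $\phi$ with
$$\ell_B(\xi_{a,b}(\phi)\otimes w)=1.$$
Take $S$ containing $v_0$ and large enough for Theorem \ref{compare} and Lemma \ref{companion}.

At finite places, $s_v(c)s_v(b)=s_v(a)s_v(b')=\inv_v(B')$. So only our fixed algebra $B'$ can contribute to the sums in Theorem \ref{compare}. With $\xi'=\xi'_{a,b'}(\phi_{B'})$, the first identity of that theorem reads
\begin{equation}\label{first}
\ell_B(\xi_{a,b}(\phi)\otimes P_{a,b})=\ell_{B'}(\xi'\otimes P'_{a,b'}).
\end{equation}
The left side is the coordinate of $P_{a,b}$ in $(\kk_\R/\kk)w$. If $L(b)=0$, then $\ell_{B'}=0$, so $P_{a,b}=0$. This proves (1).

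\smallskip\noindent\emph{The isomorphism.}
Assume $L(b)\neq0$. The local conditions of Lemma \ref{companion} give $\varepsilon(a^*)=1$. So we can choose $a^*$ as in that lemma with $L(a^*)\neq0$. Both $a^*b$ and $a^*bcb'$ are non-squares at $v_0$.

Apply the lemma to $B$ and $B'$, with the same $\lambda$. We get non-zero vectors $\gamma\in W_B^\beta$ and $\gamma'\in W_{B'}$, on which $t_1$ acts by $-\sgn\tau_1(a)$. The second identity of Theorem \ref{compare} reads
\begin{equation}\label{second}
\ell_B(\xi_{a,b}(\phi)\otimes I\gamma)=\chi_e(\lambda)\,\ell_{B'}(\xi'\otimes I\gamma').
\end{equation}
Write $I\gamma=\zeta w$ with $\zeta\in\kk_\R^\times$. The left side of \eqref{second} is $\zeta$, so the right side is non-zero. Hence there is a unique $w'\in W_{B'}$ with the same $t_1$-sign as $w$ and with $\ell_{B'}(\xi'\otimes w')=1$. Then \eqref{second} says that $I(\chi_e(\lambda)\gamma')=\zeta w'$.

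Define $\Psi_\beta$ by $w\mapsto w'$ and $\gamma\mapsto\chi_e(\lambda)\gamma'$. It commutes with $t_1$. It commutes with $I$ on $\gamma$, hence everywhere, since $I^2=-1$. Together with \eqref{first}, this gives
\begin{equation}\label{both}
\Psi_\beta(P_{a,b})=P'_{a,b'},\qquad\Psi_\beta(\gamma)=\pm\gamma'.
\end{equation}
This proves (2), because $\Psi_\beta$ is unique up to $\kk^\times$.

It remains to see that every $\beta$ arises from a pair as in (2). By (A), there is $b$ with signs $\beta$ at $\tau_2,\dots,\tau_r$ and $L(b)\neq0$, since the sign at $\tau_1$ is free to adjust the root number. Now choose $a$ with $\tau_1(ab)<0$ and $s_v(a)=s_v(b)\inv_v(B)$ for all $v\neq\tau_1$.
\end{proof}

\subsection{Elliptic curves: periods and field of definition}

Let $\pi$ belong to an elliptic curve $E/F$, and take $\kk=\Q$. Embed $F$ in $\C$ by $\tau_1$. Let $\Lambda$ be the period lattice of $\eta$, so that $E(\C)\otimes\Q=\C/\Q\Lambda$.

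By the Eichler--Shimura relation and Faltings' theorem, $E$ is parametrized by the Shimura curve of $B'$. More precisely, we may identify $W_{B'}$ with $\Q\Lambda$ so that the maps $f'\otimes\mathrm{id}$, for linear forms $f'$ on $\pi_{B'}^{H'}$, are those induced by $\mathrm{Hom}_F(\mathrm{Jac}\,X'_{H'},E)\otimes\Q$; see \cite[Chapter 3]{YZZ}. The involution $t_1$ is complex conjugation.

Call a holomorphic $r$-form $\omega$ on $X_H$ in the $\pi$-part \emph{$\beta$-rational} if
$$\int_Y\omega\in\Q\Lambda\qquad\text{and}\qquad\int_{t_1Y}\omega=\overline{\int_Y\omega}$$
for all $Y\in\pi_B^H\otimes W_B^\beta$. Holomorphic forms correspond, by integration, to the $I$-linear maps $\pi_B^H\otimes W_{B,\R}^\beta\to\C$. By Theorem \ref{main}, the $\beta$-rational ones are the maps $f\otimes\Psi_\beta$, with $f$ a linear form on $\pi_B^H$. In particular they span all holomorphic forms in the $\pi$-part. This replaces the use of Yoshida's conjecture in \cite[\S3]{G}.

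For a $\beta$-rational $\omega$ and a quadratic $\chi$ with $\chi_\infty=\beta$, Darmon's point is
$$P_\chi(\omega)=(f\otimes\Psi_\beta)(\AJ\,\mathscr T_\chi)=\int_\Delta\omega\in\C/\Q\Lambda,$$
where $\Delta$ lies in the $\beta$-eigenspace and $\partial\Delta=\Theta\mathscr T_\chi$. Up to a non-zero rational factor, this is the $\chi$-component of the point defined in \cite[\S5.1]{G}. The adelic parameter used there is absorbed by translating $\omega$.

\begin{cor}\label{field}
Let $\chi^2=1$. If \eqref{ab} fails, then $P_\chi(\omega)=0$. Otherwise order $a,b$ so that $\varepsilon(a)=-1$. Then $P_\chi(\omega)\in E(F(\sqrt a))\otimes\Q$, and $\mathrm{Gal}(\overline F/F)$ acts on it by $\chi_a$. In particular $\mathrm{Gal}(\overline F/K)$ acts by $\chi$.
\end{cor}

\begin{proof}
The first assertion is Proposition \ref{signs}. Otherwise $\varepsilon(a)\varepsilon(b)=-1$, so the ordering exists, and $\AJ\,Z_{b,a}=0$ by Lemma \ref{line}. By \eqref{half} and Theorem \ref{main}, the point is zero or a rational multiple of $P'_{a,b'}$. So it is the image of a CM divisor $Z'_{a,b'}(\phi')$ under a map defined over $F$.

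Put $K'=F(\sqrt{ab'})$. By Shimura's reciprocity law, $\mathrm{Gal}(\overline F/K')$ acts on this divisor by $\chi_{b'}$, which agrees there with $\chi_a$. Complex conjugation at $\tau_1$ acts by $t_1$, that is, by $\sgn\tau_1(a)$. This is again the value of $\chi_a$. These elements generate $\mathrm{Gal}(\overline F/F)$.
\end{proof}

\subsection{The Gross--Zagier formula}

We return to the measures of (C), and $T$ is again the stabilizer of $x$. Put $H_T=T(\A_f)\cap H$. For a non-zero holomorphic form $\omega$ corresponding to a pure tensor $\varphi$, put
$$\alpha_\chi(\omega)=\prod_{v\nmid\infty}\alpha_v(\varphi_v).$$
This is a quotient of two hermitian forms, so it is defined for every $\omega\neq0$. Write $N(\omega)=\vol(H)\int_{X_H}|\omega\wedge\bar\omega|$.

\begin{lem}\label{wald}
There is a constant $\kappa'_F>0$, independent of $E$, $B$ and $r$, with the following property. Let $(a,b)$ be admissible with $\tau_1(ab)>0$, and let $q(x)=ab$. Then
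$$\frac{\vol(H_T)^2}{N(\omega)}\Bigl|\int_{Z_{a,b}(\mathbf 1_{Hx})}\omega\Bigr|^2=\kappa'_F\,\frac{L(a)L(b)}{L(\pi,\mathrm{ad},1)}\,\alpha_\chi(\omega).$$
\end{lem}

\begin{proof}
This is (C), once we check that split and ramified real places contribute the same constant. The factor $L(\eta_{K,v},1)$ is included in the measure on $T(F_v)$. It therefore occurs squared on both sides of (C), and cancels. The other $\Gamma$-factors are the same at all real places. What remains of the two measures is, up to absolute constants, the measure defined by $|q|$ on the Lie algebras $V_v$ and $\R x$.

Suppose that passing from the geometric integrals to the adelic ones introduces factors $c_G$ and $c_T$ at $v$. The contribution of $v$ is then $c_Gc_T^{-2}$ times the integral of the matrix coefficient. Write $\boldsymbol\pi=3.14\ldots$

At a ramified place, $G(\R)=S^3/\pm1$ and $T(\R)=S^1/\pm1$. So $c_G=\boldsymbol\pi^2$ and $c_T=\boldsymbol\pi$, and the integral is $\boldsymbol\pi$. The contribution is $\boldsymbol\pi$.

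At a split place, scale $x$ so that $q(x)=1$. Then $\exp(sx)$ is a translation of hyperbolic length $2s$, so $c_T=1/2$. The stabilizer of a point has volume $\boldsymbol\pi$, and the quotient measure is a quarter of the hyperbolic area. Since $|\mathrm dz\wedge\mathrm d\bar z|$ is twice Lebesgue measure, $c_G=\boldsymbol\pi/8$. The matrix coefficient is $\cosh(s)^{-2}$ on the identity component of $T(\R)$ and $0$ on the other, so its integral is $2$. The contribution is again $\boldsymbol\pi$.
\end{proof}

Let $\hat h$ be the absolute N\'eron--Tate height. For $r=1$, the theorem of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ} gives, for quadratic $\chi$ and non-zero rational $\omega$,
\begin{equation}\label{formula}
\frac{\vol(H_T)^2}{\vol(H)}\cdot\frac{\hat h(P_\chi(\omega))}{\deg\omega}
=\kappa_F\,\frac{L'(\pi\times\chi,\frac12)}{L(\pi,\mathrm{ad},1)}\,\alpha_\chi(\omega),
\end{equation}
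with $\kappa_F>0$ depending only on $F$. To pass from their normalization to this one, note that $\deg\omega$ is the degree of the parametrization, and that $\vol(H)$ times the hyperbolic area of $X_H$ depends only on $F$. Also $\vol(H_T)P_\chi(\omega)$ is a constant multiple of the integral of the CM point against $\chi$ over $T(F)\backslash T(\A)$.

\begin{theorem}\label{GZ}
Formula \eqref{formula} holds for every $r$, every quadratic $\chi$, and every non-zero $\chi_\infty$-rational form $\omega$, with the same constant $\kappa_F$.
\end{theorem}

\begin{proof}
Both sides are unchanged when $H$ is shrunk, so we may assume that \eqref{half} makes sense. If \eqref{ab} fails, then $P_\chi(\omega)=0$ and $\alpha_\chi(\omega)=0$. Otherwise order $a,b$ so that $\varepsilon(a)=-1$. Then
$$L'(\pi\times\chi,\tfrac12)=L'(a)L(b).$$
If $L(b)=0$, both sides vanish by Theorem \ref{main}. So assume $L(b)\neq0$.

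Make the choices in the proof of Theorem \ref{main}. Take $S$ so large that, outside $S$, the group $H$ is the stabilizer of $\mathscr L$ and $x\in\mathscr L$. Normalize $\Psi_\beta$ by \eqref{both}. Let $\omega$ correspond to $f\otimes\Psi_\beta$, and put $n=f(\xi_{a,b}(\mathbf 1_{Hx}))\in\Q$.

The function $\mathbf 1_{Hx}$ is the restriction of some $\phi_0$ which is standard outside $S$. Put $Z^*=Z_{a^*,b}(\phi_0^\lambda)$. By \eqref{half}, Lemma \ref{companion} and \eqref{both},
$$P_\chi(\omega)=\pm\tfrac n2P'_{a,b'},\qquad\int_{Z^*}\omega=\pm n\gamma'\in\Q\Lambda.$$
Hence
\begin{equation}\label{ratio}
\hat h(P_\chi(\omega))=R\,\Bigl|\int_{Z^*}\omega\Bigr|^2,\qquad R=\frac{\hat h(P'_{a,b'})}{4|\gamma'|^2}.
\end{equation}

On the quadric $q=a^*b$, the function $\phi_0^\lambda$ is the characteristic function of a single $H$-orbit. So Lemma \ref{wald} applies to $Z^*$, after a translation by $G(\A_f)$. At places in $S$, the local torus and its character are those of $x$. Outside $S$ we use \eqref{unram}. Thus, in passing from $\mathscr T_\chi$ to $Z^*$, both $\vol(H_T)$ and $\alpha_\chi(\omega)$ are multiplied by
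$$\delta=\prod_{v\notin S,\ \mathrm{ord}_v(a^*)\text{ odd}}N_v^{-1/2}.$$
Combining Lemma \ref{wald} with \eqref{ratio}, we find
\begin{equation}\label{last}
\frac{\vol(H_T)^2\,\hat h(P_\chi(\omega))}{N(\omega)}=C\,\frac{L(b)\,\alpha_\chi(\omega)}{L(\pi,\mathrm{ad},1)},\qquad C=\frac{\kappa'_F\,R\,L(a^*)}\delta.
\end{equation}

The same calculation applies to $B'$ and the pair $(a,b')$, with the same $R$, $\delta$ and $\kappa'_F$. It gives \eqref{last} for a Heegner point, with $L(b')$ in place of $L(b)$ and with the same $C$. By \eqref{ab} for $B'$ and by \eqref{unram}, we may take a rational form on the curve which is spherical outside $S$ and has non-zero local integrals. Since $L(b')\neq0$, comparison with \eqref{formula} for $r=1$ gives
$$C\int_{E(\C)}|\eta\wedge\bar\eta|=\kappa_F\,L'(a).$$
Substituting this in \eqref{last} proves the theorem.
\end{proof}

Since rational forms span, we obtain the equivalences of \cite[Conjecture 5.4.4]{G} for quadratic characters.

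\begin{cor}
Assume \textup{(JL)} and $\chi^2=1$. Some point $P_\chi(\omega)$ has infinite order if and only if \eqref{local} holds at all finite places and $L'(\pi\times\chi,\frac12)\neq0$.
\end{cor}

\end{document}
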